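\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{times,amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\cp}{\operatorname{cp}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Counting Knapsack Solutions in Time\\ Near-Linear in $n$ and Sublinear in $1/\eps$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \#Knapsack problem asks how many subsets of $n$ given nonnegative integers have sum at most $T$. The fastest known randomized $(1\pm\eps)$-approximation takes $O(n+\eps^{-1-\gamma})$ time for any fixed $\gamma>0$ [Chen, Ma, Mao, and Zhang, 2026]. The fastest deterministic one takes about $n^{2.4}/\eps^{1.4}$ time [Jin, Park, and Saha, 2026].

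We break the $1/\eps$ barrier with a randomized algorithm running in $\tO(n+\eps^{-4/5})$ time, where $\tO$ hides factors polylogarithmic in $nT/\eps$. We also identify what governs the exponent: at every exponent of at least $2/3$, approximating \#Knapsack is equivalent to approximately counting the solutions of 3SUM. The same reduction gives a deterministic algorithm running in $\tO((n+1/\eps)^{1+\gamma})$ time.
\end{abstract}

\section{Introduction}

An instance of \#Knapsack consists of nonnegative integer weights $w_1,\dots,w_n$ and a capacity $T$. The task is to find the size of
\[
\Omega=\Bigl\{I\subseteq[n]:\sum_{i\in I}w_i\le T\Bigr\}.
\]
The problem is \#P-hard. It is a standard test case both for randomized approximation schemes (FPRASes) and for deterministic ones (FPTASes).

Morris and Sinclair \cite{MS} found the first FPRAS. Dyer \cite{Dyer} reduced the running time to $\tO(n^{2.5}+n^2\eps^{-2})$, Feng and Jin \cite{FJ} to $\tO(n^{1.5}\eps^{-2})$, and Jin, Park, and Saha to $\tO(n\eps^{-2})$ (see \cite{CMMZ}). Most recently, Chen, Ma, Mao, and Zhang \cite{CMMZ} reached $O(n+\eps^{-1-\gamma})$ for every fixed $\gamma>0$.

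Deterministic algorithms have lagged behind. The first ones took $\tO(n^3/\eps)$ time \cite{GKM}. Gawrychowski, Markin, and Weimann \cite{GMW} achieved $\tO(n^{2.5}/\eps^{1.5})$. Jin, Park, and Saha \cite{JPS} achieved $\tO(n^{2.4}/\eps^{1.4})$, and asked whether subquadratic time is possible deterministically.

Each of these bounds is at least linear in $1/\eps$. Unlike the linear dependence on $n$, this is not forced by the size of the input or the output.

\begin{center}
\textbf{Question:} \emph{Can \#Knapsack be approximated in time sublinear in $1/\eps$,\\ and what determines the best exponent?}
\end{center}

\paragraph{Our Results.}
We obtain a sublinear dependence on $1/\eps$ while keeping the dependence on $n$ near-linear and additive. Throughout, $\tO$ hides a factor $\log^{O(1)}(nT/\eps)$.

\begin{theorem}\label{thm:main}
\#Knapsack has an FPRAS with running time $\tO(n+\eps^{-4/5})$. For every fixed $\gamma>0$ it also has an FPRAS with running time $\tO(n+n^{1/3}\eps^{-2/3-\gamma})$, and $|\Omega|/2^n$ can be estimated to additive error $\eps$ in randomized time $\tO(n+\eps^{-2/3-\gamma})$.
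\end{theorem}

The theorem comes from an equivalence. In \emph{approximate 3SUM counting} we are given sets $A,B,C\subseteq[-T,T]$ of at most $s$ integers each. We must estimate the number of solutions of $a+b+c=0$ to within $\eps|A||B||C|$.

\begin{theorem}\label{thm:equiv}
The following hold for randomized algorithms.
\begin{enumerate}
\item If approximate 3SUM counting takes $\tO(s+\eps^{-\theta})$ time for some $\theta\in[2/3,1]$, then \#Knapsack can be approximated in $\tO(n+\eps^{-\theta-\gamma})$ time for every fixed $\gamma>0$.
\item If \#Knapsack can be approximated in $\tO(n+\eps^{-\theta})$ time for some $\theta>0$, then approximate 3SUM counting takes $\tO(s+\eps^{-\theta})$ time.
\end{enumerate}
\end{theorem}

Taking $\eps<s^{-3}/2$ in the second part solves 3SUM exactly. An exponent $\theta\le0.63$ would therefore improve the $O(s^{1.921})$ algorithm for 3SUM \cite{3SUM}.

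Our reduction can also be made deterministic, which answers the question of \cite{JPS}.

\begin{theorem}\label{thm:det}
For every fixed $\gamma>0$, \#Knapsack has an FPTAS with running time $\tO((n+1/\eps)^{1+\gamma})$.
\end{theorem}

Our bounds count bit operations and contain a fixed, large power of $\log T$. The bounds of \cite{CMMZ,JPS} treat arithmetic on weights as unit cost and do not depend on $T$, and that of \cite{CMMZ} has no logarithmic factors at all. Our polynomial improvements hold whenever $\log T\le(n/\eps)^{o(1)}$, which includes the setting of \cite{FJ}.

\subsection{Technical Overview}

\paragraph{The prior framework.}
Our outline follows \cite{CMMZ}. An exponential tilt turns $|\Omega|$ into an expectation that is only polynomially small. Inverse Littlewood--Offord theory then splits the items into a low-rank core and an exceptional set from which few items are selected. The exceptional items are added back through a signed expansion. That paper also uses lattice reduction, lattice-point sums in fixed dimension, and sampling to correct for compressed tables. Its treatments of the core and of the exceptional items each cost about $1/\eps$, and both are randomized. We replace both.

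\paragraph{Evaluating the core in polylogarithmic time.}
We show that the core can be chosen so that its distribution function can be evaluated to \emph{any} inverse polynomial precision in polylogarithmic time. Approximate structure is not enough for this. We need \emph{every} frequency with a non-negligible Fourier coefficient to be nearly orthogonal to \emph{every} core item, a property we call rigidity. A rigid sum is a projection of a polynomial on the lattice points of a fixed-dimensional polytope. We reach rigidity by pruning repeatedly. Each failure doubles the measure of a set of frequencies, so most stopping times succeed.

\paragraph{Small tables and three-fold convolutions.}
It remains to convolve a few count functions. Rounding prefix sums to relative error $1/k$ changes the answer by a factor that is the mean of a random variable in $1\pm O(1/k)$. With $k$ samples we learn this factor to within $k^{-3/2}$, so tables of size $\eps^{-2/3}$ suffice. The same rate arises in Novak's quadrature for monotone functions \cite{Nov}.

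The difficulty is that evaluating one sample exactly takes time $k$. We observe that the \emph{average} of all samples is a single prefix sum of a three-fold convolution. This reduces to approximate 3SUM counting.

\paragraph{Counting 3SUM solutions.}
We count solutions modulo a random prime by FFT, and subtract a sampled estimate of the false positives. These are rare, so the estimate has small variance. The method is fast for large sets, and small sets are handled exactly. Subtracting false positives exactly appears in \cite{KPS}. A sublinear dependence on $1/\eps$ for Hamming distances was obtained from 3SUM counting in \cite{CJVX}.

\subsection{Open Problems}
We do not determine the optimal exponent, and a gap remains between $2/3$ and $4/5$. We also do not know whether a deterministic algorithm can be sublinear in $1/\eps$, or whether the factors $\log T$ can be avoided in a unit-cost model.

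\subsection{Paper Organization}
Section~\ref{sec:pre} fixes conventions. Section~\ref{sec:core} constructs and evaluates the core. Section~\ref{sec:alg} presents the approximation schemes and proves the three theorems.

\section{Preliminaries}\label{sec:pre}

\paragraph{Assumptions.}
We assume $1\le w_i\le T$, since heavier items can be deleted and each item of weight zero doubles the count. Fix a small constant $\gamma>0$ and put
\[
N=\lceil n/\eps\rceil,\qquad K=\lceil N^\gamma\rceil,\qquad L=\lceil\log_2(NT)\rceil,\qquad j_0=\lceil2/\gamma\rceil.
\]
By decreasing $\eps$ we may assume that $N$ exceeds any given constant. Constant factors and the powers of $L$ hidden in $\tO$ may depend on $\gamma$. The constants in the exponents of $K^{O(1)}$ and $\eps^{-O(\gamma)}$ are absolute.

\paragraph{Notation.}
For real $x$, let $\|x\|$ be the distance to the nearest integer and let $e(x)=e^{2\pi ix}$. A quantity is \emph{negligible} if it is $e^{-\Omega(L^2)}$. It stays negligible after multiplication by $2^{O(L)}$.

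\paragraph{Computational Model.}
Arithmetic is charged by bit length, and real numbers are computed to $\tO(1)$ significant bits unless stated otherwise. Randomized subroutines are amplified by taking medians. A subroutine that exceeds its time bound is stopped. We use the following results on lattices.

\begin{fact}\label{fact:lat}
The following can be done in deterministic polynomial time.
\begin{enumerate}
\item For fixed $\delta>0$, approximating the closest vector in a lattice of rank $d$ within a factor $O(2^{\delta d})$ \cite{Sch,Kan}.
\item In fixed dimension, finding an integer point of a rational polytope if there is one \cite{Len}.
\item In fixed dimension, summing a rational polynomial, with degree given in unary, over the integer points of a rational polytope \cite{Bar}, \cite[Lemma 3.1]{DHKW}.
\end{enumerate}
\end{fact}

\section{Rigid Item Groups}\label{sec:core}

Fix a constant $c_0\ge1$. In this section each item $i$ is selected independently with a rational probability $p_i\in[N^{-c_0},1/2]$. For a group $D\subseteq[n]$, let $S_D$ be the weight selected from $D$, and let $p(D)=\sum_{i\in D}p_i$. For a given rational $\lambda\ge0$, define
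\[
\Phi_D(x)=\E\bigl[e^{\lambda(S_D-x)}\mathbf 1[S_D\le x]\bigr].
\]
The numbers $p_i$, $\lambda$ and $x$ have $\tO(1)$ bits.

\begin{lemma}[Core Lemma]\label{lem:core}
One can compute $\tO(1)$ candidates, each consisting of a data structure and a group $D$ with $p([n]\setminus D)=\tO(K^5)$. For at least $95\%$ of the candidates, the data structure answers every query $x$ in $\tO(1)$ time with $\Phi_D(x)\pm N^{-c_0}$. The construction takes $\tO(nK)$ time deterministically, or $\tO(n)$ time with success probability $0.9$.
\end{lemma}

We will apply the next three subsections to rounded weights. Until Section~\ref{sec:corepf}, the items therefore have arbitrary integer weights $0\le a_i\le T$, and $S_A$ refers to these weights.

\subsection{Concentration and Dissociated Sets}

For $\xi\in\mathbb R/\Z$ and groups $A,R$, define
\[
V_A(\xi)=\sum_{i\in A}p_i\|a_i\xi\|^2,\qquad W_R(\xi)=\sum_{i\in R}\|a_i\xi\|^2,\qquad \B_A=\{\xi:V_A(\xi)\le L^2\}.
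\]
The function $\sqrt{V_A}$ satisfies the triangle inequality. Since $|\sin\pi x|\ge2\|x\|$,
\begin{equation}\label{eq:char}
|\E\,e(\xi S_A)|^2=\prod_{i\in A}\bigl(1-4p_i(1-p_i)\sin^2\pi a_i\xi\bigr)\le e^{-8V_A(\xi)}.
\end{equation}
The integral of the left side is the collision probability $\cp(A)=\sum_x\Pr[S_A=x]^2$.

\begin{definition}
Let $C=2c_0+6$ and $\eta=1/(KL^3)$. A group $A$ is \emph{concentrated} if $\cp(A)\ge N^{-C}$. It is \emph{rigid} if $\|a_i\xi\|\le\eta$ for all $i\in A$ and all $\xi\in\B_A$.
\end{definition}

By \eqref{eq:char}, subsets of a concentrated group are concentrated, and $\B_A$ has measure at least $N^{-C}/2$ when $A$ is concentrated.

As in \cite{TV}, a group $R$ is \emph{$H$-dissociated} if its weights satisfy no nontrivial linear relation with integer coefficients in $[-H,H]$.

\begin{fact}\label{fact:diss}
Suppose $A$ is concentrated, $R$ is $H$-dissociated, and $(H+1)^{|R|}\ge8N^C$. Then the average of $W_R$ over $\B_A$ is at least $1/(128H^2|R|)$.
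\end{fact}
\begin{proof}
Choose $c_i$ independently and uniformly from $\{0,\dots,H\}$. The sum $\sum_{i\in R}c_ia_i$ has collision probability $(H+1)^{-|R|}$. Wherever $H\sum_{i\in R}\|a_i\xi\|\le1/8$, its characteristic function has real part at least $1/\sqrt2$. By Parseval's identity, such $\xi$ have measure at most $2(H+1)^{-|R|}\le N^{-C}/4$, which is at most half the measure of $\B_A$. Everywhere else $W_R\ge1/(64H^2|R|)$, by Cauchy--Schwarz.
\end{proof}

Let $d_0=\lceil\log_2(8N^C)\rceil$ and $|R|\le d_0$. The integer vectors $c$ with $a_i=\sum_{j\in R}c_ja_j$ form a lattice coset, if any exist. Fact~\ref{fact:lat}(1) thus gives an $\tO(1)$-time test with two outcomes. Either it finds such a vector with $|c|_1\le\beta$, or it certifies that none lies in $\{0,\pm1\}^R$. Choosing $\delta$ small, we can ensure $\beta^{2j_0}\le K$. In the first outcome we say that $R$ \emph{covers} $i$, and then for every $\xi$,
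\begin{equation}\label{eq:cover}
\|a_i\xi\|^2\le\beta^2\max_{j\in R}\|a_j\xi\|^2\le\beta^2W_R(\xi).
\end{equation}

The \emph{greedy procedure} scans a group, starting from $R=\varnothing$, and adds each uncovered item to $R$. The set $R$ stays $1$-dissociated. The procedure \emph{overflows} and stops if $|R|$ reaches $d_0$. Otherwise it \emph{finishes}, and every scanned item is a combination of the final $R$ with $|c|_1\le\beta$.

\subsection{Pruning}

Put $J=100L^2$ and $\alpha=\eta/(2JL)$, so that $\alpha^{-2}=\tO(K^2)$.

\begin{lemma}\label{lem:prune}
Given $A$, one can compute $A'\subseteq A$ with $p(A\setminus A')=\tO(K^5)$ such that, if $A$ is concentrated,
\begin{equation}\label{eq:prune}
\|a_i\xi\|^2\le\alpha^2V_A(\xi)\qquad\text{for all }i\in A'\text{ and all }\xi.
\end{equation}
This takes $\tO(nK)$ time deterministically. It also takes $\tO(n)$ randomized time, where the bound on $p(A\setminus A')$ holds in expectation and \eqref{eq:prune} fails with probability at most $2^{-L}$.
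\end{lemma}

The first proof below adapts the sampling lemma of \cite{KKT}. The second adapts the forest packing of \cite{NI}.

\begin{proof}[Randomized algorithm]
Let $m=4\beta^2/\alpha^2$. A \emph{trial} scans $A$, starting from $R=\varnothing$. Each item not covered by the current $R$ is marked, and is added to $R$ with probability $p_i/m$. The trial stops if $|R|$ reaches $d_0$. We run $O(L)$ independent trials and let $A'$ be the set of items that were never marked.

In one trial, the expected total of $p_i$ over marked items is $m\E|R|\le md_0=\tO(K^3)$. Moreover, $\E W_R(\xi)\le V_A(\xi)/m$ for every $\xi$. Suppose $A$ is concentrated. Averaging over $\B_A$, Fact~\ref{fact:diss} and Markov's inequality show that a trial overflows with probability at most $128d_0L^2/m\le1/4$.

Consider an item that a trial covers with probability less than $1/2$. Each trial marks it with probability at least $1/4$, so with the required probability no such item lies in $A'$. Now consider any other item $i$ and any $\xi$. We have $W_R(\xi)\le4V_A(\xi)/m$ with probability at least $3/4$. Some outcome therefore satisfies this bound and also covers $i$, and \eqref{eq:cover} gives \eqref{eq:prune}.
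\end{proof}

\begin{proof}[Deterministic algorithm]
We build lists $\Lambda_0,\dots,\Lambda_{j_0}$ of items with \emph{masses}. The list $\Lambda_0$ is $A$, with each $p_i$ rounded down to a power of two. Let $V_j$ be defined like $V_A$, using the masses in $\Lambda_j$. Choose a power of two $\Delta\in[K,2K)$ and put $b=\lfloor\Delta/(4d_0)\rfloor$.

To build $\Lambda_{j+1}$, treat each of the $O(L)$ masses $\pi$ separately, and place the entries of mass $\pi$ in a pool. In one round, form as many disjoint batches of $\Delta$ entries as possible from the pool. Run the greedy procedure $2b$ times in each batch, each time on the entries not selected by earlier runs. There are two cases.
\begin{itemize}
\item If at least $b$ runs overflow, \emph{discard} the sets they selected.
\item Otherwise, let $R$ be the output of the last run that finished, and let $G$ be the set it scanned. Then $|G|\ge\Delta/2$. Remove $G$ from the pool. Add the entries of $R$ to $\Lambda_{j+1}$, each with mass $\Delta\pi$, as the \emph{representatives} of the members of $G$.
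\end{itemize}
Each batch loses at least $\Delta/8$ entries. After $O(L)$ rounds the pool has fewer than $\Delta$ entries. Copy these to $\Lambda_{j+1}$ unchanged, each representing itself.

The total time is $\tO(nK)$. Also $|\Lambda_{j+1}|\le2d_0|\Lambda_j|/\Delta+\tO(K)$, so $|\Lambda_{j_0}|=\tO(K)$.

In the second case, each $i\in R$ was scanned by at least $b$ finishing runs, and their outputs are disjoint subsets of the batch. By \eqref{eq:cover}, $\|a_i\xi\|^2\le\beta^2W_{\rm batch}(\xi)/b$. Summing over representatives, batches and rounds gives $V_{j+1}\le\tO(\beta^2)V_j$. Hence $V_j\le\Gamma V_A$ for all $j$, with an explicit $\Gamma=\tO(K)$.

The sets discarded from $\Lambda_j$ are disjoint, $1$-dissociated, and of size $d_0$. If $A$ is concentrated, averaging $V_j$ over $\B_A$ and applying Fact~\ref{fact:diss} bounds their total mass by $128d_0^2\Gamma L^2$. If this bound is violated, return $A'=A$.

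Finally, discard the entries of $\Lambda_{j_0}$ with mass below $K\Gamma/\alpha^2$. Their total mass is $\tO(K^5)$. The other entries are \emph{kept}, and they satisfy $\|a_i\xi\|^2\le\alpha^2V_A(\xi)/K$. Working backwards, keep an entry of $\Lambda_j$ if it was not discarded and all its representatives are kept. Let $A'$ be the kept part of $\Lambda_0$.

Applying \eqref{eq:cover} at most $j_0$ times proves \eqref{eq:prune}, since $\beta^{2j_0}\le K$. Each representative has at least the total mass of the entries it represents. The mass not kept in $\Lambda_0$ is therefore at most the total mass discarded.
\end{proof}

\subsection{The Distribution of a Rigid Group}

\begin{lemma}\label{lem:rep}
Suppose $D$ is concentrated and rigid. In deterministic time $\tO(n)$ one can compute a dimension $t=O(1)$, a vector $u\in\Z^t$, a rational polytope $P\subseteq\mathbb R^t$ and a polynomial $G$, with degree and description length $\tO(1)$, such that
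\[
\widetilde\mu(x)=\sum_{y\in P\cap\Z^t:\ \ip uy=x}G(y)
\]
has negligible $\ell_1$-distance from the distribution of $S_D$.
\end{lemma}
\begin{proof}
If all weights are zero, take the point mass at $0$. Otherwise we proceed in four steps.

\emph{Coordinates.} Run the greedy procedure on $D$. It cannot overflow, because rigidity gives $W_R\le d_0\eta^2$ on $\B_D$, which would contradict Fact~\ref{fact:diss}. Let $g\in\Z^d$ list the selected weights. We obtain vectors $c_i$ with $a_i=\ip{c_i}g$ and $|c_i|_1\le\beta$.

Fix a constant $t_0$ with $K^{t_0}\ge8N^C$. By the same argument, no $t_0$ entries of $g$ are $K$-dissociated. For every set of $t_0$ entries, find a relation with coefficients in $[-K,K]$ using Fact~\ref{fact:lat}(2). Let $\mathcal N\subseteq\mathbb Q^d$ be the span of these relations. Any $t_0$ unit vectors are dependent modulo $\mathcal N$, so $\mathcal N$ has codimension $t<t_0$.

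Compute a $d\times t$ matrix $M$ whose columns form a basis of $\Z^d\cap\mathcal N^\perp$. Write $g=Mu$ and $v_i=M^\top c_i$. Then $a_i=\ip u{v_i}$. Hence $S_D=\ip uY$, where $Y$ is the sum of the vectors $v_i$ of the selected items. Define
\[
\Sigma=\sum_{i\in D}p_iv_iv_i^\top+\eta^{-2}M^\top M.
\]

Take $\xi\in\B_D$. By rigidity, $\xi g=z+\vartheta$ with $z\in\Z^d$ and $|\vartheta|_\infty\le\eta$. For each relation $c$ that we found, the integer $\ip cz=-\ip c\vartheta$ has absolute value at most $t_0K\eta<1$, so it is zero. Thus $z=Mz'$ for some $z'\in\Z^t$, and $\vartheta=M\omega$ with $\omega=\xi u-z'$.

The number $\ip{v_i}\omega=\ip{c_i}\vartheta$ is congruent to $a_i\xi$ modulo $1$, and its absolute value is at most $\beta\eta<1/2$. Its absolute value therefore equals $\|a_i\xi\|$. We conclude that
\begin{equation}\label{eq:lift}
\xi u\in\omega+\Z^t,\qquad \omega^\top\Sigma\omega\le V_D(\xi)+d\le2L^2.
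\end{equation}

\emph{Normalization.} From an $LDL^\top$ decomposition, compute a rational matrix $Q$ with $Q^\top Q\preceq\Sigma\preceq4Q^\top Q$. Write $\bar y=Q^{-\top}y$. Since $\Sigma\succeq\eta^{-2}M^\top M$, we have $|Q^{-\top}M^\top c|\le2\eta|c|$ for every $c$. The following three properties result.
\begin{enumerate}
\item[(i)] Every nonzero $z\in\Z^t$ has $|Qz|\ge|Mz|/(2\eta)\ge1/(2\eta)$.
\item[(ii)] Each $|\bar v_i|\le1$, and $\bar Y$ has covariance at most $4I$. By Bernstein's inequality, $|\bar Y-\E\bar Y|_\infty>L^2$ has negligible probability.
\item[(iii)] The lattice $Q^{-\top}\Z^t$ is spanned over $\mathbb R$ by lattice vectors of length at most $1$, namely the images of the rows of $M$. Its Voronoi cell thus has diameter $O(1)$, so every unit cube contains $O(|\det Q|)$ of its points.
\end{enumerate}

\emph{Smoothing.} Define
\[
\kappa(x)=\prod_{j=1}^t\frac{\sin6\pi Lx_j}{\pi x_j}e^{-\pi x_j^2},\qquad
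\psi(y)=\frac{\kappa(\bar y)}{|\det Q|},\qquad G_0(y)=\E\,\psi(y-Y).
\]
The transform $\widehat\kappa$ is the indicator of $[-3L,3L]^t$ convolved with the density $e^{-\pi|\zeta|^2}$. By Poisson summation,
\[
\chi(\omega):=\sum_{y\in\Z^t}\psi(y)e(\ip y\omega)=\sum_{z\in\Z^t}\widehat\kappa(Q\omega-Qz).
\]
By (i), this is the Gaussian measure of a union of disjoint cubes, so $0\le\chi\le1$. By \eqref{eq:lift}, $1-\chi(\xi u)$ is negligible for $\xi\in\B_D$.

The projection of $G_0$ under $y\mapsto\ip uy$ has Fourier transform $\chi(\xi u)\,\E\,e(\xi S_D)$. Outside $\B_D$, the second factor is negligible by \eqref{eq:char}. The two Fourier transforms thus differ negligibly everywhere. So at each integer, the projection of $G_0$ differs negligibly from the distribution of $S_D$. The same holds in $\ell_1$ on $[0,nT]$, because $nT\le2^L$.

\emph{Polynomial approximation.} Let
\[
P=\{y:|\bar y-\E\bar Y|_\infty\le2L^2,\ 0\le\ip uy\le nT\}.
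\]
We have $|\kappa(x)|\le(6L)^te^{-\pi|x|^2}$. By (ii) and (iii), the sum of $|G_0|$ over points violating the first constraint is negligible. By (iii), $P$ contains $\tO(|\det Q|)$ integer points. It therefore suffices to approximate $\E\kappa(\bar y-\bar Y)$ on $P$ by a polynomial, with negligible error.

Put $\Pi=8L^2$ and
\[
\kappa^*(x)=\Pi^{-t}\sum_{\zeta\in\Pi^{-1}\Z^t,\ |\zeta|_\infty\le4L}\widehat\kappa(\zeta)e(\ip\zeta x).
\]
The terms with $|\zeta|_\infty>4L$ have negligible sum. By Poisson summation, $\kappa^*(x)$ is thus negligibly close to $\sum_{z\in\Z^t}\kappa(x+\Pi z)$, and hence to $\kappa(x)$ when $|x|_\infty\le3L^2$. Both functions are bounded by $\tO(1)$, so by (ii) we may replace $\kappa$ by $\kappa^*$.

Now $\E\kappa^*(\bar y-\bar Y)$ is a combination of $\tO(1)$ functions $e(\ip\zeta{\bar y-\E\bar Y})$. Each coefficient is $\Pi^{-t}\widehat\kappa(\zeta)$ times a value of the characteristic function of $\bar Y-\E\bar Y$, and can be computed as a product in $\tO(n)$ time. On $P$ the phases are $O(L^3)$. Replace each exponential by its Taylor polynomial of degree $O(L^3)$, take the real part, round the coefficients, and divide by $|\det Q|$. This gives $G$.
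\end{proof}

\subsection{Core Lemma}\label{sec:corepf}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
At \emph{scale} $\ell\in\{0,\dots,L\}$, use the weights $a_i=\lfloor w_i/2^\ell\rfloor$. Let $A_0=[n]$. Obtain $A_j$ by applying Lemma~\ref{lem:prune} to $A_{j-1}$ at every scale and intersecting the results. The candidates are $A_1,\dots,A_J$, and $p([n]\setminus A_J)=\tO(K^5)$. In the randomized case this bound follows from Markov's inequality, and a union bound covers all uses of \eqref{eq:prune}.

Fix a scale, and call $j$ \emph{bad} if $A_j$ is concentrated but not rigid. We claim that at most $L+1$ indices are bad. At most one $j$ has $A_j$ concentrated and $A_{j-1}$ not. For the others, consider the increasing sets
\[
X_j=\bigl\{\xi:\sqrt{V_{A_j}(\xi)}\le(j+1)L\bigr\}.
\]
Suppose $j$ is bad and $A_{j-1}$ is concentrated. Choose $\xi\in\B_{A_j}$ and $i\in A_j$ with $\|a_i\xi\|>\eta$. By \eqref{eq:prune}, every $\zeta\in X_{j-1}$ has $\|a_i\zeta\|\le\alpha jL\le\eta/2$. So $\xi+X_{j-1}$ is disjoint from $X_{j-1}$. It lies in $X_j$ by the triangle inequality, so the measure at least doubles. The set $X_0$ contains an interval of length $2^{-L}$, and the claim follows.

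Since $(L+1)^2\le J/20$, at least $95\%$ of the candidates are bad at no scale. Let $D$ be such a candidate. Go through the scales $\ell=L,L-1,\dots$, maintaining that $D$ is concentrated, and hence rigid, at the current scale. This holds at scale $L$, where all weights are zero.

At each scale, apply Lemma~\ref{lem:rep}. Compute $\sum_x\widetilde\mu(x)^2$ using Fact~\ref{fact:lat}(3) in dimension $2t$. This gives $\cp(D)$ up to negligible error. Stop if $\ell=0$ or if the value is at most $N^{-2c_0-4}$.

Suppose we do not stop. The sum at the next scale is twice the current sum plus a number in $\{0,\dots,n\}$. By Cauchy--Schwarz, $\cp(D)$ falls by a factor of at most $n+1$, so $D$ stays concentrated.

At the final scale, let $S'$ be the selected sum for the weights $2^\ell a_i$. If $\ell=0$, then $S'=S_D$. Otherwise every atom of $S'$ is at most $\sqrt2N^{-c_0-2}$, and $0\le S_D-S'<n2^\ell$. The distribution functions of $S'$ and $S_D$ thus differ by $O(N^{-c_0-1})$. The function $s\mapsto e^{\lambda(s-x)}\mathbf 1[s\le x]$ has total variation at most $2$. Replacing $S_D$ by $S'$ therefore changes $\Phi_D(x)$ by $O(N^{-c_0-1})$.

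To answer a query $x$, sum $G(y)\exp(\lambda(2^\ell\ip uy-x))$ over the integer points of $P$ with $2^\ell\ip uy\le x$. With negligible error, we may omit exponents below $-L^2$ and replace the exponential by a Taylor polynomial of degree $O(L^2)$. Fact~\ref{fact:lat}(3) then evaluates the sum in $\tO(1)$ time.
\end{proof}

\section{Approximation Schemes for \#Knapsack}\label{sec:alg}

\subsection{Count Functions}

A \emph{count function} is a map $f:\{0,\dots,U\}\to\Z_{\ge0}$. Its \emph{mass} is $|f|=\sum_xf(x)$, its \emph{size} is the size of its support, and its \emph{prefix sum} is $f^\le(x)=\sum_{y\le x}f(y)$. It is \emph{explicit} if we have a sorted list of its nonzero values. We write $\star$ for convolution.

The next lemma concerns sums of independent variables given by oracles, a problem also studied in \cite{LS}. We prove it in Section~\ref{sec:conv}. The notation $O^*$ hides a factor $(qR)^{O(1)}$ with an absolute exponent, and a power of $\log(qU/\eps)$ that may depend on $\gamma$.

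\begin{lemma}[Convolution Lemma]\label{lem:conv}
Let $f_1,\dots,f_q$ be count functions of mass at most $2^R$, given by oracles for their prefix sums. Then $(f_1\star\dots\star f_q)^\le(U)$ can be approximated within a factor $1\pm\eps$ in
\begin{enumerate}
\item[(a)] deterministic time $O^*(\eps^{-1-O(\gamma)})$;
\item[(b)] randomized time $O^*(\eps^{-\theta-O(\gamma)})$, under the hypothesis of Theorem~\ref{thm:equiv}(1);
\item[(c)] randomized time $O^*((\sigma^{1/3}\eps^{-2/3})^{1+O(\gamma)})$, if all but one of the functions have size at most $\sigma\le1/\eps$.
\end{enumerate}
\end{lemma}

\subsection{The Algorithm}

Facts~\ref{fact:tilt} and~\ref{fact:signed} are versions of arguments in \cite{CMMZ}. We include their proofs.

For $\lambda\ge0$, put $\phi_i=e^{-\lambda w_i}$, $p_i=\phi_i/(1+\phi_i)$ and $B(\lambda)=e^{\lambda T}\prod_i(1+\phi_i)$. Select each item with probability $p_i$. A set $I$ then occurs with probability $e^{\lambda(T-w(I))}/B(\lambda)$, where $w(I)$ is its weight.

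\begin{fact}\label{fact:tilt}
In deterministic time $\tO(n)$ one can find $\lambda$ with $B(\lambda)\le8n|\Omega|$.
\end{fact}
\begin{proof}
We show that $\min_\lambda B(\lambda)\le4n|\Omega|$. This is clear if $|\Omega|\ge2^{n-1}$. Otherwise, some $\lambda$ makes the selected set feasible with probability exactly $1/2$. By the Efron--Stein inequality,
\[
\frac14\le\sum_i\ \sum_{I\in\Omega:\ I\cup\{i\}\notin\Omega}\Pr[I\cup\{i\}\text{ is the selected set}]\le\frac{n|\Omega|}{B(\lambda)}.
\]
The function $\ln B$ is convex and $nT$-Lipschitz, and it attains its minimum in $[0,n]$. Bisection finds the minimum of $B$ within a factor of $2$.
\end{proof}

Fix this $\lambda$ and write $B=B(\lambda)$. An error of $O(B/N^2)$ is $o(\eps|\Omega|)$, and we call it \emph{harmless}. At most $Bp_i$ feasible sets contain item $i$. Deleting all items with $\phi_i<N^{-3}$ is therefore harmless, and it only decreases $B$. Now $\lambda w_i\le3\ln N$ for all $i$.

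Round each $p_i$ to $L^3$ bits, which changes the distribution negligibly, and apply the Core Lemma with $c_0=4$. We run the rest of the algorithm on every candidate and output the median. It suffices to analyze a candidate $D$ whose data structure is correct.

Let $F_D(y)$ count the subsets of $D$ with weight at most $y$, and put $B_D=\prod_{i\in D}(1+\phi_i)$. Then
\[
F_D(y)=B_De^{\lambda y}\Phi_D(y)\le B_De^{\lambda y}.
\]

Let $E$ be the set of the other items. Choose an integer $h=\tO(K^5)$ with $h\ge10\sum_{i\in E}\phi_i+L^2$, and put $H=2Kh^2$. Let $E_0$ consist of the $H$ lightest items of $E$, or all of $E$ if there are fewer. Put $E_1=E\setminus E_0$. Every $i\in E_1$ has $\phi_i\le h/H$. Hence the sums $s_j=\sum_{i\in E_1}\phi_i^j$ satisfy $s_1\le h/10$, and $s_j\le(2K)^{1-j}$ for $j\ge2$.

Let $P_j(z)=\sum_{i\in E_1}z^{jw_i}$. For a finitely supported sequence $\mathbf r=(r_1,r_2,\dots)$ of nonnegative integers, define $\ex(\mathbf r)=\sum_j(j-1)r_j$ and
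\[
\sum_yg_{\mathbf r}(y)z^y=\prod_{i\in E_0}(1+z^{w_i})\prod_jP_j(z)^{r_j},\qquad
Z_{\mathbf r}=\frac{\sum_yg_{\mathbf r}(y)F_D(T-y)}{\prod_jj^{r_j}r_j!}.
\]
Call $\mathbf r$ \emph{retained} if $r_1\le h$ and $\ex(\mathbf r)\le j_0$. There are $O(h)$ retained sequences.

\begin{fact}\label{fact:signed}
We have $|\Omega|=\sum_{\mathbf r}(-1)^{\ex(\mathbf r)}Z_{\mathbf r}$ and $\sum_{\mathbf r}Z_{\mathbf r}\le3|\Omega|$. The sum of $Z_{\mathbf r}$ over the sequences that are not retained is harmless.
\end{fact}
\begin{proof}
The identity follows from $\prod_{i\in E_1}(1+z^{w_i})=\exp(\sum_j(-1)^{j-1}P_j/j)$.

Using $F_D(y)\le B_De^{\lambda y}$ and $\prod_{i\in E_1}(1+\phi_i)\ge e^{s_1-s_2/2}$, we get
\[
Z_{\mathbf r}\le2B\cdot\frac{e^{-s_1}s_1^{r_1}}{r_1!}\cdot(2K)^{-\ex(\mathbf r)}.
\]
At most $2^k$ choices of $(r_2,r_3,\dots)$ have $\ex(\mathbf r)=k$, and $K^{j_0}\ge N^2$. The Poisson tail beyond $h$ is at most $2^{-h}e^{s_1}$. This proves the last assertion.

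Since $\exp(\sum_jP_j/j)=\prod_{i\in E_1}(1-z^{w_i})^{-1}$, the sum $\sum Z_{\mathbf r}$ counts feasible multisets in which items of $E_1$ may repeat. Those with more than $h$ elements from $E$ number at most
\[
B2^{-h}\prod_{i\in E_0}(1+2\phi_i)\prod_{i\in E_1}(1-2\phi_i)^{-1}\le B2^{-h}e^{0.4h},
\]
which is harmless.

Among the others, let $m_k$ count those with $k$ surplus copies. Replacing a surplus copy by an unused item of $E_0$ preserves feasibility, and gives at least $H-h$ different results. Each result arises in at most $h^2$ ways. So $m_k\le m_{k-1}/2$, while $m_0\le|\Omega|$.
\end{proof}

For retained $\mathbf r$, the function $g_{\mathbf r}$ is supported on $[0,U]$, where $U=(H+h+2j_0)\max_iw_i$. Note that $\lambda U=\tO(K^{11})$. We now turn the relevant part of $F_D$ into a count function. Put $\nu=N^{-3}B_De^{\lambda(T-U)}$, and for $0\le x\le U$ define
\[
\mathrm{lo}(x)=F_D(T-U+x)/\nu=N^3e^{\lambda x}\Phi_D(T-U+x),\qquad \mathrm{hi}(x)=\mathrm{lo}(x)+2e^{\lambda x}.
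\]
Both functions are nondecreasing. One query to the data structure gives an integer $o(x)\in[\mathrm{lo}(x),\mathrm{hi}(x)]$ with $\tO(K^{11})$ bits.

To make these values monotone, place $\{0,\dots,U\}$ in a balanced search tree. Let $x^-$ and $x^+$ be the nearest ancestors of $x$ on its left and right. Define $f_0^\le(x)$ as the median of $f_0^\le(x^-)$, $o(x)$ and $f_0^\le(x^+)$, where a missing ancestor has value $-\infty$ or $+\infty$ respectively. This function is nondecreasing, and evaluating it takes $O(\log U)$ queries. By induction it lies between $\mathrm{lo}$ and $\mathrm{hi}$, because these bounds are nondecreasing.

For each retained $\mathbf r$, the algorithm applies the Convolution Lemma with accuracy $\eps/10$ to estimate
\[
Z'_{\mathbf r}=\frac{\nu\,(f_0\star g_{\mathbf r})^\le(U)}{\prod_jj^{r_j}r_j!}.
\]
The inputs are $f_0$ and the factors of $g_{\mathbf r}$. After sorting $E_1$, the prefix sums of $P_j$ are available by binary search. The algorithm outputs the sum of the estimates with signs $(-1)^{\ex(\mathbf r)}$, in floating-point form.

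\paragraph{Correctness}
Passing from $Z_{\mathbf r}$ to $Z'_{\mathbf r}$ raises each value $F_D(y)$ by at most $2N^{-3}B_De^{\lambda y}$. Summing over all multisets, the total increase is at most
\[
2N^{-3}B\prod_{i\in E_1}(1-\phi_i^2)^{-1}\le4N^{-3}B,
\]
which is harmless. By Fact~\ref{fact:signed}, the estimation errors add up to at most $0.4\eps|\Omega|$, and all other errors are harmless. The output is therefore $(1\pm\eps)|\Omega|$.

\paragraph{Time Complexity}
Preprocessing takes $\tO(nK)$ time deterministically, or $\tO(n)$ time with randomization. There are $\tO(K^5)$ calls to the Convolution Lemma, with $q,R=\tO(K^{11})$, and an oracle query costs $\tO(K^{O(1)})$. Part (a) thus gives total time $\tO(nK+K^{O(1)}\eps^{-1-O(\gamma)})$. Rescaling $\gamma$ proves Theorem~\ref{thm:det}.

Part (b) gives total time $\tO(n+n^{O(\gamma)}\eps^{-\theta-O(\gamma)})$. Since $n^a\eps^{-b}\le n+\eps^{-b/(1-a)}$ for $0<a<1$, this proves Theorem~\ref{thm:equiv}(1). Lemma~\ref{lem:3sum} below supplies some $\theta<4/5$, and choosing $\gamma$ small gives the first bound of Theorem~\ref{thm:main}.

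If $n\ge\eps^{-2/5}$, the second bound follows from the first. Otherwise $K=\eps^{-O(\gamma)}$, and we use part (c) with $\sigma=\max\{n,2\}$.

For the additive bound, take $\lambda=0$. Then $B=2^n$, so harmless errors are $o(\eps2^n)$. Also $|E|\le h$, so $E_1$ is empty, and part (c) applies with $\sigma=2$.

\subsection{Approximate 3SUM Counting}

\begin{lemma}\label{lem:3sum}
Suppose 3SUM solutions can be counted exactly in $\tO(s^\rho)$ time. Then approximate 3SUM counting takes randomized time $\tO(s+\eps^{-2\rho/(2\rho+1)})$.
\end{lemma}

The trivial value $\rho=2$ gives exponent $4/5$, and hence an FPRAS in time $\tO(n+\eps^{-4/5-\gamma})$. Truly subquadratic algorithms exist for 3SUM \cite{AV}, and therefore for its counting version \cite{CVX}. Large integers are first reduced modulo a random prime. So we may take some $\rho<2$, which gives an exponent below $4/5$. This is our only use of those two results.

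\begin{proof}
By symmetry, let $C$ be the largest set, with $|C|=s$. We give an algorithm with running time $\tO(s+1/(\eps\sqrt s))$. This suffices, because $\min\{s^\rho,1/(\eps\sqrt s)\}\le\eps^{-2\rho/(2\rho+1)}$.

Let $r=\lceil\log_2s\rceil+5$ and $k=\max\{2s,\lceil10r/(\eps\sqrt s)\rceil\}$. We perform $r$ rounds. In each round, choose $p$ uniformly among the first $k\lceil\log_2(3T+1)\rceil$ primes. A nonzero integer in $[-3T,3T]$ is divisible by $p$ with probability at most $1/k$. Among the remaining elements of $C$, let $C'$ be those that are alone in their residue class. We estimate the number of solutions in $A\times B\times C'$, and then delete $C'$.

One FFT counts the triples in $A\times B\times C'$ with $p\mid a+b+c$. Call $(a,b)$ \emph{spurious} if $a+b+c$ is a nonzero multiple of $p$ for some $c\in C'$. A pair matches at most one element of $C'$ modulo $p$. The number of solutions is therefore the FFT count minus the number of spurious pairs. One table lookup tests whether a pair is spurious, and we estimate their number from $k$ uniformly random pairs.

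Given $p$, this estimate is unbiased. If a fraction $\varphi$ of the pairs are spurious, its variance is at most $(|A||B|)^2\varphi/k$. Since $\E\varphi\le s/k$, the root-mean-square error of a round is at most
\[
\frac{|A||B|\sqrt s}k=\frac{|A||B||C|}{k\sqrt s}.
\]
The total error thus exceeds $\eps|A||B||C|$ with probability at most $1/100$. An element survives a round with probability at most $s/k\le1/2$. So all of $C$ is processed with probability at least $31/32$. Each round takes $\tO(k)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}(2)]
In each of the three nonempty sets, repeat all elements equally often, so that each list has between $s$ and $2s$ entries. Give an entry $a$ the weight $10T+a$. Use capacity $30T+\tau$ with $\tau\in\{-1,0\}$. Feasible sets have at most three items, so there are $O(s^3)$ of them.

Inclusion--exclusion over the lists that are included counts the feasible sets meeting all three lists. These are exactly the triples with $a+b+c\le\tau$. Subtracting the counts for the two values of $\tau$ gives the number of solutions. Hence $O(1)$ calls with accuracy $\Theta(\eps)$ estimate the fraction of triples that are solutions to within $\eps$.
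\end{proof}

\subsection{Convolution Lemma}\label{sec:conv}

All functions are truncated to $\{0,\dots,U\}$, and all masses have $O^*(1)$ bits. We need a way to sparsify, a way to sample, and a way to evaluate two-fold and three-fold convolutions. The sparsification is that of \cite{GMW}, adapted to inexact queries.

\begin{fact}\label{fact:sparse}
Suppose a query $x$ returns a value between $f^\le(x)$ and $(1+1/k)f^\le(x)$. Then $O(\log U)$ batches of $O^*(k)$ queries yield an explicit $\widetilde f$ of size $O^*(k)$ with $\widetilde f^\le=(1\pm1/k)f^\le$. If the answers are exact, the support of $\widetilde f$ is contained in that of $f$.
\end{fact}
\begin{proof}
Consider the positive integers $v$ with at most $\lceil\log_2k\rceil+1$ significant bits, up to the answer at $U$. For all of them in parallel, use binary search to find a point $b_v$ whose answer is at least $v$, while the answer at $b_v-1$ is below $v$. The answer at $-1$ is $0$. Put $\widetilde f^\le(x)=\max\{v:b_v\le x\}$, or $0$ if there is no such $v$.

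If $b_v\le x$, then $v\le(1+1/k)f^\le(x)$. If $v\le f^\le(x)$, then $b_v\le x$. These give the two bounds. With exact answers, each $b_v$ is a jump of $f^\le$.
\end{proof}

\begin{fact}\label{fact:sample}
Suppose $(f_1\star\dots\star f_q)^\le(U)>0$. In expected time $O^*(1)$ one can sample a tuple $(y_1,\dots,y_q)$ with $\sum_jy_j\le U$, with probability proportional to $\prod_jf_j(y_j)$.
\end{fact}
\begin{proof}
Let $\tau=1/(4q)$ and let $g_0$ be the unit mass at $0$. Use Fact~\ref{fact:sparse} to compute explicit functions $g_j$ of size $O^*(1)$ with $g_j^\le=(1\pm\tau)(f_j\star g_{j-1})^\le$.

Start with $x=U$ and take $j=q,\dots,1$. Continue with probability $(1-\tau)(f_j\star g_{j-1})^\le(x)/g_j^\le(x)$, and otherwise restart. Choose $y_j$ with probability proportional to $f_j(y_j)g_{j-1}^\le(x-y_j)$, and subtract it from $x$. To make this choice, first pick a point $z$ with probability proportional to $g_{j-1}(z)f_j^\le(x-z)$. Then pick $y_j\le x-z$ by binary search in $f_j^\le$.

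The probabilities telescope. One attempt outputs each feasible tuple with probability $(1-\tau)^q\prod_jf_j(y_j)/g_q^\le(U)$. An attempt succeeds with probability at least $(1-2\tau)^q\ge1/2$.
\end{proof}

The next fact reduces relative estimates for inequalities to additive estimates for equations.

\begin{fact}\label{fact:blocks}
Let $r\in\{2,3\}$, and let $f_1,\dots,f_r$ be explicit. Estimating $(f_1\star\dots\star f_r)^\le(x)$ within a factor $1\pm\delta$ reduces to $O^*(1)$ estimates of single values of convolutions $f_1'\star\dots\star f_r'$, each with additive error $\Omega(\delta/\log(2U))\prod_j|f_j'|$. Each $f_j'$ has size at most that of $f_j$. For $r=2$, the functions $f_j'$ do not depend on $x$, and the estimate can be made one-sided.
\end{fact}
\begin{proof}
View each $f_j$ as a sorted multiset. Its block $0$ is the first element. Its block $b\ge1$ consists of the elements with ranks in $(2^{b-1},2^b]$. Call an $r$-tuple of blocks \emph{active} if their minima sum to at most $x$. Only active tuples contribute to the answer.

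Lower each nonzero index of an active tuple by one. Every combination of elements from the resulting blocks has sum at most $x$. This operation at most halves each block's mass, and it is at most $2^r$-to-one. Hence the products of masses of the active tuples sum to at most $4^r(f_1\star\dots\star f_r)^\le(x)$. It thus suffices to estimate each active tuple's contribution to within $\delta/4^r$ times its product of masses. Adding these known error bounds makes the estimate one-sided.

For nonnegative integers $a,b,z$, let $a_\ell,b_\ell,z_\ell$ denote their $\ell$th bits. Then
\[
\mathbf 1[a+b>z]=\sum_\ell\mathbf 1\Bigl[\Bigl\lfloor\frac a{2^{\ell+1}}\Bigr\rfloor+\Bigl\lfloor\frac b{2^{\ell+1}}\Bigr\rfloor=\Bigl\lfloor\frac z{2^{\ell+1}}\Bigr\rfloor\Bigr]\,\mathbf 1[a_\ell+b_\ell>z_\ell].
\]
Indeed, consider $\lfloor z/2^\ell\rfloor-\lfloor a/2^\ell\rfloor-\lfloor b/2^\ell\rfloor$ as $\ell$ decreases. It starts at zero, it can first become negative only from zero, and it then stays negative.

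Take $z=x$ when $r=2$. When $r=3$, take $z=x-y$, where $y\le x$ is the third summand. Splitting according to the three bits expresses the number of infeasible combinations through $O(\log(2U))$ equations.
\end{proof}

For two functions we solve the equations deterministically, building a modulus one prime at a time as in \cite{CL}. A related bound for small universes appears in \cite{FJX}.

\begin{fact}\label{fact:pair}
Given explicit $f,f'$ of size at most $k$ and a set of at most $k$ points, one can compute $f\star f'$ at all these points to within $|f||f'|/k$, in deterministic time $O^*(k^{1+O(\gamma)})$.
\end{fact}
\begin{proof}
We may assume $k^\gamma\ge8$. Let $g$ be the untruncated convolution. Let $g_M(z)$ be the sum of $g$ over the residue class of $z$ modulo $M$, and let $e_M=g_M-g\ge0$. One FFT computes $g_M$ in $O^*(M+k)$ time.

Let $\mathcal P$ consist of the first $\lceil k^\gamma\rceil\lceil\log_2(2U+1)\rceil$ primes. For every $M$ and $z$, the average of $e_{Mp}(z)$ over $p\in\mathcal P$ is at most $k^{-\gamma}e_M(z)$. Start with $M=1$. Then, $\lceil1/\gamma\rceil+1$ times, multiply $M$ by the prime that minimizes the sum of $g_{Mp}$ over the query points. Now $M=O^*(k^{1+2\gamma})$, and the average of $e_M$ over the query points is at most $|g|/(8k)$.

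We can tell which points are accurate, because
\[
g_M(z)-\min_{p\in\mathcal P}g_{Mp}(z)\in[e_M(z)/2,\ e_M(z)].
\]
Output $g_M(z)$ wherever this quantity is at most $|g|/(2k)$. These answers are within the required error, and they cover at least half of the points. Repeat on the remaining points.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conv}]
We transform the list of functions in $2q-1$ steps. Each of the first $q$ steps sparsifies one input. Each later step merges two explicit functions $f,f'$ into a sparsification of $f\star f'$. Thus every step replaces some $g$ by an explicit $\widetilde g$ of size $O^*(k)$ with $\widetilde g^\le=(1\pm1/k)g^\le$. By Facts~\ref{fact:sparse}, \ref{fact:blocks} and~\ref{fact:pair}, a step takes $O^*(k^{1+O(\gamma)})$ time. At the end, one explicit function remains.

Let $Z$ and $\widetilde Z$ be the prefix sums at $U$ of the convolution of the whole list, before and after a step. Then $\widetilde Z=(1\pm1/k)Z$. Taking $k=\lceil10q/\eps\rceil$ proves (a).

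For (b) and (c), first use (a) with constant accuracy to test whether the answer is zero. If it is not, it suffices to estimate every ratio $Z/\widetilde Z$ within a factor $1\pm\eps/(10q)$.

Sample a feasible tuple for the new list using Fact~\ref{fact:sample}. Let $x$ be $U$ minus the sum of all its coordinates other than that of $\widetilde g$. If $\bar g$ is the convolution of the other functions, then $x$ has probability $\bar g(U-x)\widetilde g^\le(x)/\widetilde Z$. Since $g^\le$ and $\widetilde g^\le$ have the same zeros,
\[
\frac Z{\widetilde Z}=\E\left[\frac{g^\le(x)}{\widetilde g^\le(x)}\right].
\]
The ratio inside the expectation lies in $1\pm2/k$. By Hoeffding's inequality, its average over independent samples $x_1,\dots,x_{k'}$ has error $O^*(1/(k\sqrt{k'}))$ with high probability. In the first $q$ steps, each term of the average costs one oracle query. It remains to compute the average in a merging step.

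For (b), take $k=k'=O^*(\eps^{-2/3})$. The average equals
\[
(f\star f'\star f'')^\le(U),\qquad\text{where}\quad f''(y)=\sum_{j:\ x_j=U-y}\frac1{k'\,\widetilde g^\le(x_j)}.
\]
After scaling and rounding, $f''$ is a count function of size at most $k'$ whose values have $O^*(1)$ bits. Apply Fact~\ref{fact:blocks} with $r=3$. Then use the binary digits of the values to write each function as a nonnegative combination of $O^*(1)$ indicators of sets. This leaves $O^*(1)$ instances of approximate 3SUM counting, with $s=O^*(\eps^{-2/3})$ and accuracy $\eps/O^*(1)$. They take $O^*(\eps^{-\theta})$ time, which proves (b).

For (c), order the merges so that $f'$ always has size at most $\sigma$. This is possible because sparsifying an input does not enlarge its support. Each term $(f\star f')^\le(x_j)$ can then be computed exactly in $O^*(\sigma)$ time. Take $k=O^*(\sigma^{1/3}\eps^{-2/3})$ and $k'=\lceil(\sigma\eps)^{-2/3}\rceil$. Then $k\sqrt{k'}$ is large enough for the required accuracy, and $\sigma k'=O(\sigma^{1/3}\eps^{-2/3})$. This proves (c).
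\end{proof}

\end{document}
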